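# Instability of anisotropic stationary solutions for the gravitational Vlasov–Poisson system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the radial orbit instability for the gravitational Vlasov–Poisson system. A spherical galaxy whose distribution function decreases with the energy is known to be stable under spherical perturbations, and under all perturbations if it is isotropic. We show that the generalized polytropes $(E_0-E)_+^kL^{-b}$, $k>0$, $0<b<1$, have infinitely many purely growing bar modes, however weak the anisotropy. We also show that every $C^1$ isotropic model is a $C^1$-limit of spherical equilibria that decrease with the energy and are linearly and nonlinearly unstable.

The growing modes come from a Morse index, computed in a symmetric subspace and followed along an analytic family of self-adjoint operators.

**Key words.** Vlasov–Poisson system, galaxy models, radial orbit instability, Morse index, resonance, nonlinear instability.

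## 1. Introduction

On time scales over which encounters between stars are negligible, a galaxy is described by a density $f(t,x,v)\ge0$ on $\mathbb R^3\times\mathbb R^3$ that solves

$$\partial_tf+v\cdot\nabla_xf-\nabla U_f\cdot\nabla_vf=0,\qquad U_f=-|x|^{-1}*\rho_f,\qquad \rho_f=\int f\,dv. \tag{1.1}$$

The basic models of elliptical galaxies and star clusters are the spherical stationary solutions

$$f_0=F(E,L),\qquad E=\tfrac12|v|^2+U(|x|),\qquad L=|x\times v|,\qquad U=U_{f_0}$$

(see [6]). Such a model is *isotropic* if $F_L=0$, and *radially anisotropic* if $F_L\le0$ and $F_L\not\equiv0$.

The classical stability condition is $F_E<0$. For isotropic models it gives linear stability, by the work of Antonov [2] and of Doremus, Feix and Baumann [8]. Lemou, Méhats and Raphaël [17] proved that it gives orbital stability as well. For anisotropic models the condition is known to give stability under *spherical* perturbations; see Guo [11] for polytropes and [16] for general models. The unstable models of Guo and Lin [12] and of Wang, Guo, Lin and Zhang [28] violate $F_E<0$.

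Astronomers have long expected that the condition does not protect an anisotropic model from nonspherical perturbations, and that an excess of radial orbits turns the sphere into a bar. This is the *radial orbit instability*. It goes back to Antonov [3] and to Polyachenko and Shukhman [27], and it was observed numerically in [4, 23]. Its mechanism is the alignment of slowly precessing orbits described by Lynden-Bell [21]; see the review [22].

The closest earlier work is that of Palmer and Papaloizou [24]. From an asymptotic analysis of the resonant part of the response, they predicted infinitely many growing modes whenever $F$ is unbounded as $L\to0$. The prediction was re-examined for polytropes, partly numerically, in [26]. We know of no mathematical proof of it, and of no proof that any regular solution of (1.1) of the form $F(E,L)$ with $F_E<0$ is unstable.

We obtain the following results.

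- Theorem 5.1 proves the prediction of [24] for radially anisotropic models that satisfy an integrability condition on $\nabla_vf_0$.
- Theorem 6.1(a) shows that an arbitrarily small mass of nearly radial orbits, with bounded $C^1$ density, makes any isotropic model linearly and nonlinearly unstable.
- Theorem 6.1(b) shows that the same can be done by a perturbation that is arbitrarily small in $C^1$, placed at a higher resonance.

All these models satisfy $F_E<0$. So the stability theorem for isotropic models does not extend to any $C^1$ neighborhood of them among spherical equilibria.

Our use of a Morse index has a parallel in the study of the Korteweg–de Vries equation on star graphs by Angulo Pava and Cavalcante [1], which builds on Lopes [20]. There, a real eigenvalue of a Hamiltonian operator is forced by a Morse index, and the skew-symmetric factor is never inverted. The index is computed in a symmetric subspace and followed along an analytic family, where it can change only through a kernel.

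Avoiding the inversion matters here, because the skew-symmetric factor $\{f_0,\cdot\}$ has an infinite-dimensional kernel. The invariant cone of [1, 20] is not available, because the energy of an anisotropic model may have infinitely many negative directions. We therefore eliminate the velocity variable first and apply an index argument to an operator acting on potentials. This reduction is not new: it is Goodman's variational test [10], and it is the dispersion operator of Lin [18] and of Guo and Lin [12]. The main work lies in bounding the Morse index from below for self-consistent equilibria.

Section 2 studies orbits in a central field, and Section 3 introduces the stationary solutions. The instability criterion is in Section 4, and it is applied in Sections 5 and 6. The Appendix passes from linear to nonlinear instability.

**Notation.** We write $r=|x|$, and $\|\cdot\|_p$ for the $L^p$ norm. The space $\mathcal H$ is the real space $\dot H^1(\mathbb R^3)$ with inner product $\frac1{4\pi}\int\nabla\phi\cdot\nabla\chi$. The Morse index of a self-adjoint operator $A$ is $\operatorname{ind}A$. Divided differences are written $W[s_1,s_2]$ and $W[s_1,s_2,s_3]$. Spherical harmonics are real and have mean square one on the sphere. The letters $c,C$ denote positive constants.

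## 2. Preliminaries

### 2.1. Orbits in a central field

Let $\rho(r)$ be continuous on $(0,\infty)$, positive on $(0,R)$ and zero for $r\ge R$, and suppose that

$$\rho(r)\le C_0r^{-b},\qquad 0\le b<1. \tag{2.1}$$

Its potential satisfies $U'=M(r)/r^2$, where $M(r)$ is the mass inside radius $r$. Put $E_0=U(R)$ and $\mathcal S=\{E<E_0,\ L>0\}$. The flow $\varphi_t$ of $\ddot x=-\nabla U$ preserves $\mathcal S$, $E$, $L$ and Lebesgue measure.

Since $r^3U'$ increases, $U+L^2/2r^2$ has a single critical point. Apart from the null set of circular orbits, each orbit in $\mathcal S$ therefore oscillates between simple turning points $0<r_-<r_+<R$.

Let $(r(t),\vartheta(t))$ be polar coordinates in the plane of the orbit, with $r(0)=r_+$, $\vartheta(0)=0$ and $\dot\vartheta=L/r^2$. Then $r$ is even with period $T$, while $\vartheta$ is odd and $\vartheta(t+T)=\vartheta(t)+\Theta$. Both $T$ and $\Theta$ are $C^1$ functions of $(E,L)$. For rotation-invariant integrands,

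$$dx\,dv=8\pi^2L\,dL\,dE\,dt,\qquad 0\le t<T. \tag{2.2}$$

For real $g\in C_c^\infty(0,\infty)$ and $m\in\mathbb Z$ we expand

$$g(r(t))e^{im\vartheta(t)}=\sum_{n\in\mathbb Z}g_{n,m}e^{i\omega_{n,m}t},\qquad \omega_{n,m}=\frac{m\Theta-2\pi n}{T}. \tag{2.3}$$

The coefficients are real and satisfy

$$g_{n,m}=g_{-n,-m}=\frac2T\int_0^{T/2}g(r(t))\cos\big(m\vartheta(t)-\omega_{n,m}t\big)\,dt,\qquad \sum_ng_{n,m}^2\le\|g\|_\infty^2. \tag{2.4}$$

### 2.2. Nearly radial orbits

The inequality $\Theta>\pi$ below is classical [7]. We also need a linear upper bound on $\Theta-\pi$ that survives a density cusp.

**Lemma 2.1.** *Suppose that $\rho$ is strictly decreasing on $(0,R)$. There are constants $L_0,c,C$, depending only on $b$, $C_0$ and positive upper and lower bounds for $R$ and $M(R)$, such that every orbit in $\mathcal S$ with $r_+\ge R/2$ and $L\le L_0$ has the following properties.*

1. *$c\le T\le C$ and $0<\Theta-\pi\le CL\le\pi/2$.*
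2. *If $g$ is supported in $(R/2,\infty)$ and does not change sign on $(0,r_+)$, then $|g_{1,2}|\ge c\int_0^{r_+}|g|\,dr$.*

*Proof.* Put $s=r^2$, $s_\pm=r_\pm^2$ and $U=W(s)$. The function $W'=M(r)/2r^3$ is strictly decreasing, and on $(0,R^2]$

$$c\le W'(s)\le Cs^{-b/2},\qquad (sW)''=\pi\rho+\frac{M(r)}{4r^3}\ge c.$$

Along the orbit,

$$\tfrac14\dot s^2=2s(E-W)-L^2=2(s-s_-)(s_+-s)\,q(s),\qquad q(s)=(sW)[s_-,s,s_+]\ge c.$$

Leibniz's rule gives $q=\gamma-s\beta(s)$, where $\gamma=W[s_-,s_+]$ and $\beta=-W[s_-,s,s_+]>0$. The two equations $E=W(s_\pm)+L^2/2s_\pm$ give $L^2=2\gamma s_-s_+$. Hence $s_-\le CL^2$, and for small $L_0$ we have $s_-\le R^2/8$ and $s_+-s_-\ge R^2/8$.

Let $d\nu=ds/\sqrt{(s-s_-)(s_+-s)}$ on $(s_-,s_+)$. Then $\int d\nu=\pi$ and $\int s^{-1}d\nu=\pi/\sqrt{s_-s_+}$, so

$$T=\int\frac{d\nu}{\sqrt{2q}}\le C,\qquad \Theta-\pi=\frac L{\sqrt2}\int\big(q^{-1/2}-\gamma^{-1/2}\big)\frac{d\nu}s.$$

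It follows that $0<\Theta-\pi\le CL\int\beta\,d\nu$. Moreover,

$$\beta(s)=\frac{W[s_-,s]-W[s,s_+]}{s_+-s_-}\le C\,W[s_-,s]\le C(s-s_-)^{-b/2}.$$

Since $b<1$, we get $\int\beta\,d\nu\le C$. The speed is bounded on $\mathcal S$ and $r_+-r_-\ge c$, so $T\ge c$. This proves 1, after reducing $L_0$.

If $0\le t\le T/2$ and $r(t)\ge R/2$, then $0\le\vartheta(t)\le4Lt/R^2$. Also $\omega_{1,2}=2(\Theta-\pi)/T\le CL$. For small $L_0$, the cosine in (2.4) is therefore at least $1/2$ wherever $g(r(t))\ne0$. Since $dt\ge c\,|dr|$, we obtain 2. ∎

## 3. Stationary solutions

### 3.1. Generalized polytropes

Let

$$F=(E_0-E)_+^kL^{-b},\qquad 0<b<1,\qquad 0<k<\tfrac72-\tfrac32b. \tag{3.1}$$

For these exponents and each value of $E_0-U(0)>0$, Batt, Faltenbacher and Horst [5] proved that (1.1) has a stationary solution of the form (3.1) with finite mass and finite radius. The case $b=0$ gives the isotropic polytropes.

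### 3.2. Perturbations of an isotropic model

By an *isotropic model* we mean a nonzero, compactly supported stationary solution

$$f_*=\Phi\big(y_*(r)-\tfrac12|v|^2\big),$$

where $\Phi\in C^1(\mathbb R)$ vanishes on $(-\infty,0]$ and $\Phi'>0$ on $(0,\infty)$. Here $y_*=E_0-U$, and $y_*$ vanishes at the radius $R_*$ of the model. The isotropic polytropes with $1<k<7/2$ are examples.

We use the variable $\eta=E_0-E$. For a function $G(\eta,L)$, and a point $x$ with $|x|=r$, set

$$\varrho_G(r,y)=\int G\big(y-\tfrac12|v|^2,|x\times v|\big)\,dv.$$

**Lemma 3.1.** *Let $G\ge0$ be a $C^1$ function of $(\eta,L^2)$ that vanishes for $\eta\le0$. Suppose that*

$$\varrho_G(r,y)\le\kappa r^{-1/2}\qquad\text{for }0<r\le2R_*,\ y\le y_*(0).$$

*If $\kappa$ is small, then (1.1) has a stationary solution $f_0=\Phi(\eta)+G(\eta,L)\in C_c^1(\mathbb R^6)$, and $y=E_0-U$ satisfies*

$$\|y-y_*\|_{C^1[0,2R_*]}\le C\kappa.$$

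*Its radius and mass tend to those of $f_*$ as $\kappa\to0$. The constant $C$ depends only on $f_*$.*

*Proof.* Solve

$$y'(r)=-\frac{4\pi}{r^2}\int_0^rs^2\big(\varrho_\Phi(y(s))+\varrho_G(s,y(s))\big)\,ds,\qquad y(0)=y_*(0).$$

The integrand is nonnegative, locally Lipschitz in $y$, and zero for $y\le0$. So there is a unique global solution, and it decreases. Subtracting the equation for $y_*$ gives

$$|y'-y_*'|(r)\le C\sup_{[0,r]}|y-y_*|+C\kappa,\qquad r\le2R_*.$$

Gronwall's lemma yields the estimate. Since $y_*'(R_*)<0$, the function $y$ has a zero $R$ near $R_*$, beyond which the density vanishes. Take $E_0=-M(R)/R$ and $U=E_0-y$. ∎

## 4. Linear instability criterion

Let $D=v\cdot\nabla_x-\nabla U\cdot\nabla_v$. The linearization of (1.1) at $f_0$ is

$$\partial_th+Dh=\nabla U_h\cdot\nabla_vf_0. \tag{4.1}$$

For $\operatorname{Re}\lambda>0$ put

$$\mathcal R_\lambda u=(\lambda+D)^{-1}u=\int_0^\infty e^{-\lambda s}\,u\circ\varphi_{-s}\,ds.$$

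This operator commutes with multiplication by functions of $(E,L)$. Its norm is at most $1/\operatorname{Re}\lambda$ on every space $L^p(\mathcal S)$ weighted by such a function.

**Definition 4.1.** A *growing mode* with rate $\lambda>0$ is a nonzero $h\in L^1(\mathcal S)$ such that $\nabla U_h\in L^2$ and $h=\mathcal R_\lambda(\nabla U_h\cdot\nabla_vf_0)$. In that case $e^{\lambda t}h$ solves (4.1), and $f_0$ is called *linearly unstable*.

### 4.1. The criterion

We assume the following about the stationary solution $f_0=F(E,L)$.

- **$S_1$)** $F$ is continuous on $\{L>0\}$ and vanishes for $E\ge E_0$, where $U(0)<E_0<0$. On $\{E<E_0,\ L>0\}$ it is $C^1$ and $F_E<0$.
- **$S_2$)** The density $\rho=\rho_{f_0}$ is continuous on $(0,\infty)$, and for some $b\in[0,1)$,
$$\rho+\int|F_E|\,dv+r\int|F_L|\,dv\le Cr^{-b}.$$

The radius $R$ is defined by $U(R)=E_0$. For radially anisotropic models we add:

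- **$S_3$)** $F_L\le0$.

**Remark 4.2.**

1. The polytropes (3.1) satisfy $S_1)$–$S_3)$. Indeed, for $\alpha>-1$ and $\sigma<2$, the integral $\int(y-\frac12|v|^2)_+^\alpha L^{-\sigma}dv$ is a constant multiple of $r^{-\sigma}y^{\alpha+(3-\sigma)/2}$.
2. The solutions of Lemma 3.1 satisfy $S_2)$ with $b=0$.
3. Under $S_1)$ and $S_3)$ the density is strictly decreasing on $(0,R)$. This is seen from $\rho=\int F(U(r)+\frac12|v|^2,r|v_\perp|)\,dv$, where $v_\perp$ is the tangential velocity.

The vector $\nabla_vL$ has length $r$ and points along $v_\perp$. Hence

$$\nabla\phi\cdot\nabla_vf_0=F_E\,D\phi+F_L\,\partial_\vartheta\phi,\qquad |\partial_\vartheta\phi|\le r|\nabla\phi|,$$

where $\partial_\vartheta$ is the angular derivative in the plane of the orbit. For $\phi\in\mathcal H$ define

$$h_\lambda[\phi]=\mathcal R_\lambda(\nabla\phi\cdot\nabla_vf_0)=F_E(\phi-\lambda\mathcal R_\lambda\phi)+F_L\mathcal R_\lambda\partial_\vartheta\phi. \tag{4.2}$$

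By $S_2)$, both expressions are continuous from $\mathcal H$ to $L^1(\mathcal S)$. They agree for smooth $\phi$, hence for all $\phi$. Set

$$a_\lambda(\phi,\chi)=(\phi,\chi)_{\mathcal H}+\iint\chi\,h_\lambda[\phi]\,dx\,dv.$$

**Lemma 4.3.** *The form $a_\lambda$ is represented on $\mathcal H$ by $A_\lambda=I+K_\lambda$. The operator $K_\lambda$ is compact, extends holomorphically to $\operatorname{Re}\lambda>0$, and tends to zero in norm as $\lambda\to+\infty$. If $\lambda>0$ and $0\ne\phi\in\ker A_\lambda$, then $h_\lambda[\phi]$ is a growing mode with potential $\phi$.*

*Proof.* The weight $r^{-1-b}$ belongs to $L^p(\{r<R\})$ for some $p>3/2$. By $S_2)$ and Rellich's theorem, $\mathcal H$ embeds compactly in $L^2(|F_E|\,dx\,dv)$ and in $L^2(|F_L|\,dx\,dv)$. Also $\iint|F_L||\partial_\vartheta\phi|^2\le C\|\phi\|_{\mathcal H}^2$. Compactness and holomorphy now follow from (4.2).

As $\lambda\to+\infty$, the second term of (4.2) contributes $O(1/\lambda)$. In the first term, $I-\lambda\mathcal R_\lambda$ tends to zero strongly, so its product with the compact embedding tends to zero in norm.

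If $A_\lambda\phi=0$ and $h=h_\lambda[\phi]$, then $\Delta\phi=4\pi\rho_h$. The function $\phi-U_h$ is harmonic and lies in $L^6$, so it vanishes. ∎

Fix a spherical harmonic $Y$ of degree $\ell\ge1$. Let $\mathcal H_Y$ be the closure in $\mathcal H$ of the functions $g(r)Y(x/r)$ with $g\in C_c^\infty(0,\infty)$. The Legendre polynomial has the expansion $P_\ell(\cos\alpha)=\sum_mp_me^{im\alpha}$, where $m=-\ell,-\ell+2,\dots,\ell$ and $p_m=p_{-m}>0$.

The next formula is the response of a stellar system in action-angle variables, familiar from [15, 27].

**Lemma 4.4.** *For $\lambda>0$, the space $\mathcal H_Y$ is invariant under $A_\lambda$, and $A_\lambda$ is self-adjoint on it. For $\phi=gY$ and $\chi=\tilde gY$,*

$$(K_\lambda\phi,\chi)_{\mathcal H}=8\pi^2\iint TL\sum_{n,m}p_m\,\frac{\omega_{n,m}(F_E\,\omega_{n,m}+mF_L)}{\lambda^2+\omega_{n,m}^2}\,g_{n,m}\tilde g_{n,m}\,dE\,dL. \tag{4.3}$$

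*Proof.* Take $\chi=\tilde g\tilde Y$, with $\tilde Y$ any spherical harmonic. The left side does not change if $\phi$ and $\chi$ are composed with the same rotation $O$. We average over $O$, using

$$\int_{SO(3)}Y(Oe)\tilde Y(Oe')\,dO=\langle Y,\tilde Y\rangle\,P_\ell(e\cdot e').$$

The average vanishes if $\tilde Y\perp Y$, which proves the invariance.

If $\tilde Y=Y$, the averaging replaces $\chi(x(t))\phi(x(t'))$ by

$$\sum_mp_m\,\tilde g(r(t))e^{-im\vartheta(t)}\,g(r(t'))e^{im\vartheta(t')}.$$

On the term $(n,m)$ of (2.3), the operator $\mathcal R_\lambda(F_ED+F_L\partial_\vartheta)$ is multiplication by

$$\frac{i(F_E\,\omega_{n,m}+mF_L)}{\lambda+i\omega_{n,m}}.$$

Integrate with (2.2) and Parseval's identity. The imaginary parts of the terms $(n,m)$ and $(-n,-m)$ cancel, and we obtain (4.3). That formula is symmetric in $g$ and $\tilde g$. ∎

**Theorem 4.5.** *Assume $S_1)$ and $S_2)$. If $\operatorname{ind}(A_{\lambda_0}|_{\mathcal H_Y})\ge N$ for some $\lambda_0>0$, then there are $N$ linearly independent growing modes with rates greater than $\lambda_0$ and potentials in $\mathcal H_Y$. The rates of the growing modes with potential in $\mathcal H_Y$ form a bounded set with no accumulation point in $(0,\infty)$, and each has finite multiplicity.*

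*Proof.* Let $\mu_1(\lambda)\le\mu_2(\lambda)\le\cdots$ be the min-max values of $A_\lambda$ on $\mathcal H_Y$. They are continuous in $\lambda$, and those below $1$ are eigenvalues, repeated according to multiplicity.

The first $N$ are negative at $\lambda_0$, and by Lemma 4.3 they are positive for large $\lambda$. So each of them vanishes somewhere in $(\lambda_0,\infty)$, and

$$\sum_{\lambda>\lambda_0}\dim\ker\big(A_\lambda|_{\mathcal H_Y}\big)\ge N.$$

Lemma 4.3 turns these kernels into growing modes. Conversely, the potential of a growing mode lies in $\ker A_\lambda$ and determines the mode. The last assertion is therefore the analytic Fredholm theorem. ∎

Since $F_E<0$, formula (4.3) gives the inequality that we use from now on. For $\phi=gY$,

$$a_\lambda(\phi,\phi)\le\|\phi\|_{\mathcal H}^2+16\pi^2\sum_{m>0}mp_m\iint TLF_L\sum_n\frac{\omega_{n,m}\,g_{n,m}^2}{\lambda^2+\omega_{n,m}^2}\,dE\,dL. \tag{4.4}$$

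### 4.2. An estimate for bar modes

For $\ell=2$, only $m=2$ appears in (4.4), and $p_2=3/8$. In the next statement, $L_0$ and the constants depend only on the quantities listed in Lemma 2.1.

**Proposition 4.6.** *Assume $S_1)$–$S_3)$, and let $\ell=2$ and $g\in C_c^\infty(R/2,R)$. Suppose that $F_L=0$ on every orbit in $\mathcal S$ with $L>L_0$ that meets the support of $g$. Then $\phi=gY$ satisfies*

$$a_\lambda(\phi,\phi)\le\|\phi\|_{\mathcal H}^2+C\|g\|_\infty^2\|F_L\|_{L^1(\mathcal S)}-Q_\lambda(g),$$

*where*

$$Q_\lambda(g)=12\pi^2\iint TL|F_L|\,\frac{\omega_{1,2}\,g_{1,2}^2}{\lambda^2+\omega_{1,2}^2}\,dE\,dL.$$

*As $\lambda\downarrow0$, the quantity $Q_\lambda(g)$ increases to a limit*

$$Q_0(g)\ge c\iint|F_L|\,g_{1,2}^2\,dE\,dL.$$

*Proof.* Lemma 2.1 applies to every orbit that contributes to (4.4). On these orbits $\pi<\Theta\le3\pi/2$.

For $n\le1$ we have $\omega_{n,2}>0$, so these terms of (4.4) are nonpositive. We keep only the term $n=1$, which is $-Q_\lambda(g)$.

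For $n\ge2$ we have $|\omega_{n,2}|\ge\pi/T\ge c$. By (2.2) and (2.4), these terms add up to at most $C\|g\|_\infty^2\|F_L\|_{L^1(\mathcal S)}$.

The last claim follows from monotone convergence and

$$\frac{TL}{\omega_{1,2}}=\frac{T^2L}{2(\Theta-\pi)}\ge c.\qquad∎$$

The destabilizing term has lost the factor $L$ of the phase-space measure (2.2), while the stabilizing terms retain it. This is the source of the instability.

## 5. Linear instability of radially anisotropic models

**Theorem 5.1.** *Let $f_0$ satisfy $S_1)$–$S_3)$. Suppose that $F(E,L)\to\infty$ as $L\to0$, for every $E$ in some interval $(E_1,E_0)$. Then, for each spherical harmonic $Y$ of degree two, there are growing modes with potentials $g_j(r)Y$ and rates*

$$\lambda_1>\lambda_2>\cdots>0,\qquad\lambda_j\to0.$$

*In particular, every polytrope (3.1) is linearly unstable.*

The proof rests on the following count.

**Lemma 5.2.** *Under these hypotheses, $\operatorname{ind}(A_\lambda|_{\mathcal H_Y})\to\infty$ as $\lambda\downarrow0$.*

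*Proof.* Choose $r_0\in(R/2,R)$ so close to $R$ that

$$U(r_0)>E_1,\qquad 2R^2\big(E_0-U(r_0)\big)\le L_0^2.$$

Every orbit in $\mathcal S$ that reaches $r\ge r_0$ then has $L\le L_0$. So Proposition 4.6 applies to every $g$ supported in $(r_0,R)$.

Given $N$, take $r_0<r_1<\dots<r_{2N}<R$. For $j=1,\dots,N$, take a nonzero function $g^j\ge0$ in $C_c^\infty(r_{2j-2},r_{2j-1})$. Let $g=\sum c_jg^j$ with $\sum c_j^2=1$, and let $j$ be the least index with $c_j\ne0$.

Fix a nondegenerate compact interval $I\subset(U(r_{2j-1}),U(r_{2j}))$. There is $L_1>0$ such that $r_{2j-1}<r_+<r_{2j}$ for $E\in I$ and $L\le L_1$. On these orbits $g=c_jg^j$, so Lemma 2.1 gives $|g_{1,2}|\ge c|c_j|$. Therefore

$$Q_0(g)\ge c\,c_j^2\int_I\big(F(E,0+)-F(E,L_1)\big)\,dE=+\infty.$$

The functions $Q_\lambda$ are continuous on the sphere $\sum c_j^2=1$, and they increase to $+\infty$ at each of its points. By compactness they do so uniformly. The other two terms in Proposition 4.6 are bounded on this sphere, because $F_L\in L^1(\mathcal S)$ by $S_2)$. Hence $a_\lambda$ is negative definite on an $N$-dimensional subspace for all small $\lambda$. ∎

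*Proof of Theorem 5.1.* By Lemma 5.2 and Theorem 4.5, there are infinitely many independent growing modes with potentials in $\mathcal H_Y$. Their rates are bounded, have finite multiplicity, and can accumulate only at $0$. The polytropes are covered by Remark 4.2. ∎

## 6. Linear and nonlinear instability near an isotropic model

Initial data $f(0)\ge0$ in $C_c^1(\mathbb R^6)$ give unique global classical solutions of (1.1) [25].

We call a stationary solution $f_0\in C_c^1$ *nonlinearly unstable* if there are $\varepsilon_*>0$ and $h_0\in C_c^\infty$ with the following property. For all small $\delta>0$ we have $f_0+\delta h_0\ge0$, and the solution $f^\delta$ with this initial value satisfies

$$\inf_{z\in\mathbb R^3}\big\|\rho_{f^\delta}(t_\delta)-\rho_{f_0}(\cdot-z)\big\|_1\ge\varepsilon_*\qquad\text{at some time }t_\delta=O(|\log\delta|). \tag{6.1}$$

This excludes orbital stability in $L^1(\mathbb R^6)$.

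**Theorem 6.1.** *Let $f_*$ be an isotropic model. There are two families of spherical stationary solutions $f_w=F_w(E,L)\in C_c^1(\mathbb R^6)$, defined for small $w>0$. Their members satisfy $\partial_EF_w<0$ on $\{E<E_0\}$, and they are linearly and nonlinearly unstable. Moreover:*

*(a) The first family is radially anisotropic and uniformly bounded, and $f_w\to f_*$ in $L^p$ for $1\le p<\infty$. Its members have a growing mode of degree two.*

*(b) The second family satisfies $f_w\to f_*$ in $C^1(\mathbb R^6)$.*

We construct the two families in the next two lemmas. For the first, fix a smooth nonincreasing function $\zeta$ with $\zeta(0)=1$ and $\zeta=0$ on $[1,\infty)$.

**Lemma 6.2.** *Let $G_w=Z\,\Phi(\eta)\,\zeta(L^2/w^2)$. If $Z$ is large enough, then for all small $w$ Lemma 3.1 gives a solution with a growing mode of degree two.*

*Proof.* The condition $L\le w$ means $|v_\perp|\le w/r$. Hence

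$$\varrho_{G_w}\le CZ\min\{1,w^2/r^2\}\le CZw^{1/2}r^{-1/2}.$$

So Lemma 3.1 applies when $Zw^{1/2}$ is small. The solution satisfies $S_1)$–$S_3)$. It also satisfies (2.1) with $b=1/2$ and with $C_0$ independent of $Z$ and $w$. The constants of Lemma 2.1 and Proposition 4.6 are therefore independent of $Z$ and $w$ as well.

The derivative $F_L$ is supported in $\{L\le w\}$, where it is at most $CZ/w$ in absolute value. This part of $\mathcal S$ has measure $O(w^2)$. Thus $\|F_L\|_{L^1(\mathcal S)}\le CZw$.

Fix a nonzero $g\ge0$ in $C_c^\infty(0.6R_*,0.7R_*)$, and let $I=[y_*(0.9R_*),y_*(0.8R_*)]$. For small $w$, the orbits with $\eta\in I$ and $L\le w$ have $r_+>0.7R_*$. On them $|g_{1,2}|\ge c$ by Lemma 2.1, so

$$Q_0(g)\ge cZ\int_I\Phi(\eta)\,d\eta.$$

For $w\le L_0$, Proposition 4.6 now gives

$$\limsup_{\lambda\downarrow0}a_\lambda(gY,gY)\le C+CZw-cZ.$$

This is negative if we first fix $Z$ large and then take $w$ small. Theorem 4.5 applies. ∎

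The second family uses a resonance at positive angular momentum. It exploits the unboundedness of the Hilbert transform on $L^\infty$. Hagstrom and Morrison [14] used the same fact to destabilize homogeneous plasmas. Here we must also control the displacement of the resonance caused by the change of potential.

**Lemma 6.3.** *There are functions $G_w\ge0$, supported in a fixed compact subset of $\{\eta>0,\ L>0\}$, with $G_w\to0$ in $C^1$, such that the following holds. For small $w$, Lemma 3.1 applies with $\kappa=Cw^{3/2}$, and the resulting solution satisfies $S_1)$ and $S_2)$ and has a growing mode of even degree.*

*Proof.* **Step 1: choice of the resonance.** Let $\Theta_*(\eta,L)$ be the angle $\Theta$ for $f_*$. Fix $\eta_1\in(0,y_*(R_*/2))$. By Lemma 2.1, $\Theta_*(\eta_1,L)>\pi$ for small $L$, and $\Theta_*(\eta_1,L)\to\pi$ as $L\to0$. So $\partial_L\Theta_*(\eta_1,\cdot)>0$ on some interval.

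Dyadic rationals are dense. Hence this interval contains a point $L_1$ with

$$\Theta_*(\eta_1,L_1)=2\pi n/m,\qquad n\text{ odd},\quad m\ge2\text{ a power of }2.$$

Put $\xi=m\Theta_*-2\pi n$, and let $Y$ have degree $\ell=m$.

At $(\eta_1,L_1)$ we have $\omega_{n,m}=0$. By (2.4), $g_{n,m}>0$ there if $g\ge0$ is a narrow bump centered at $r_+$. Fix such a $g$. At the same point, all other pairs $(n',m')$ with $0<m'\le m$ satisfy $|m'\Theta_*-2\pi n'|\ge2\pi/m$, because $n$ and $m$ are coprime.

Choose a small closed rectangle $I\times J$ of noncircular orbits around $(\eta_1,L_1)$, on which

$$\partial_L\xi\ge c,\qquad g_{n,m}\ge c,\qquad |\omega_{n',m'}|\ge c\ \text{ for all those other pairs}. \tag{6.2}$$

Shrink $I$ so that, for each $\eta\in I$, the function $\xi(\eta,\cdot)$ vanishes in the middle third of $J$.

**Step 2: the perturbation.** Put $\epsilon_w=|\log w|^{-1/2}$. Let $B_w\ge0$ be a smooth even function, nonincreasing on $[0,\infty)$, such that:

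- $B_w$ is constant on $[0,w^{5/4}]$ and vanishes on $[w,\infty)$;
- $|B_w'|\le\epsilon_w$ everywhere, and $B_w'=-\epsilon_w$ on $[2w^{5/4},w/2]$.

Then $B_w\le w$, and

$$\int\frac{|B_w'(\xi)|}{|\xi|}\,d\xi\ge c\,|\log w|^{1/2}. \tag{6.3}$$

Fix a nonzero smooth function $\alpha\ge0$ supported in the interior of $I$. Define $G_w=\alpha(\eta)B_w(\xi(\eta,L))$ on $I\times J$, and $G_w=0$ elsewhere. For small $w$ this is a $C^1$ function with $\|G_w\|_{C^1}\le C\epsilon_w$. Since $\Phi'\ge c$ on $I$, the function $\Phi+G_w$ has positive derivative in $\eta$ for $\eta>0$.

In the variables $(\eta,L)$,

$$\varrho_{G_w}(r,y)=\frac{4\pi}{r^2}\iint\frac{G_w\,L\,dL\,d\eta}{\sqrt{2(y-\eta)-L^2/r^2}},$$

where the integral is over the set on which the radicand is positive. For each $\eta$, the variable $L$ ranges over an interval of length $O(w)$. The integral in $L$ is therefore at most $Cw\cdot rw^{1/2}$. Also $\varrho_{G_w}$ vanishes for small $r$, since $L\ge c$ on the support of $G_w$. So Lemma 3.1 applies with $\kappa=Cw^{3/2}$.

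**Step 3: the perturbed orbits.** The radial equation is $\ddot r=y'(r)+L^2/r^3$, and $\|y-y_*\|_{C^1}\le Cw^{3/2}$. For $(\eta,L)\in I\times J$ the turning points are simple and stay away from $r=0$. By Gronwall's lemma, the turning points, the trajectories over one period, $T$ and $\Theta$ all change by $O(w^{3/2})$.

Thus the last two bounds in (6.2) persist for the new solution, and its resonant frequency satisfies

$$T\omega_{n,m}=\xi+O(w^{3/2}).$$

On the support of $F_L=\alpha B_w'(\xi)\,\partial_L\xi$ we have $|\xi|\ge w^{5/4}$. Hence, for small $w$,

$$\tfrac12\le T\omega_{n,m}/\xi\le2\qquad\text{on the support of }F_L.$$

**Step 4: the negative direction.** In (4.4), the nonresonant terms contribute $O(\epsilon_w)$, uniformly in $\lambda$. The resonant term is nonpositive, because $\xi B_w'(\xi)\le0$. As $\lambda\downarrow0$ it converges to a limit that is at most

$$-c\iint\alpha(\eta)\,\frac{|B_w'(\xi)|}{|\xi|}\,\partial_L\xi\,dL\,d\eta.$$

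By (6.3),

$$\limsup_{\lambda\downarrow0}a_\lambda(gY,gY)\le C-c\,|\log w|^{1/2}.$$

This is negative for small $w$, and Theorem 4.5 applies. ∎

*Proof of Theorem 6.1.* Take the families of Lemmas 6.2 and 6.3. In both cases $y\to y_*$ in $C^1$, and the supports are uniformly bounded.

In the first case $f_w$ is uniformly bounded and converges to $f_*$ on $\{L>0\}$, which gives convergence in $L^p$. In the second case $G_w\to0$ in $C^1$, with support away from $L=0$, which gives convergence in $C^1$.

The growing modes have even degree, so they are even under $(x,v)\mapsto(-x,-v)$. Proposition 7.1 below gives nonlinear instability. ∎

**Remark 6.4.**

1. The distance $\varepsilon_*$ in (6.1) depends on $w$. There is thus no conflict with the orbital stability of $f_*$.
2. Nonlinear instability is proved only for $C^1$ models. For the unbounded models of Theorem 5.1 the result is linear.
3. Polytropes with $b\ge1$ are not covered. For them $\nabla_vf_0$ is not locally integrable.

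## 7. Appendix

We show that a growing mode produces nonlinear instability. The bootstrap follows Guo and Strauss [13]. Estimating the field through the characteristics, so that no derivative is lost, is in the spirit of Lin [19]. Here *even* means invariant under $(x,v)\mapsto(-x,-v)$.

**Proposition 7.1.** *Let $f_0\in C_c^1(\mathbb R^6)$ satisfy $S_1)$ and $S_2)$. If $f_0$ has an even growing mode, then it is nonlinearly unstable.*

*Proof.* The density is continuous and radial, so $\nabla U$ is globally Lipschitz. Let $\Lambda$ be a Lipschitz constant of the vector field $(v,-\nabla U)$.

**Step 1: the linear flow.** Let $\mathcal X$ be the space of even functions in $L^4(\mathcal S)$. For $h\in\mathcal X$ we have $\|\nabla U_h\|_\infty\le C\|h\|_4$. The map $h\mapsto\nabla U_h\cdot\nabla_vf_0$ is compact on $\mathcal X$, because $W^{1,4}$ of a ball embeds compactly in $C^0$. So (4.1) is $\partial_th=\mathcal Lh$, where $\mathcal L$ is a compact perturbation of the generator $-D$ of a group of isometries.

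The growing mode belongs to $\mathcal X$. Indeed, $\nabla U_h\in L^2$ gives $h\in L^2$, hence $\nabla U_h\in L^6$, hence $h\in L^6$.

We use a standard fact about such perturbations [9, Sections IV.2 and V.3]. For each $\sigma>0$, the spectrum of $\mathcal L$ in $\{\operatorname{Re}\lambda\ge\sigma\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. On the complementary spectral subspace, $e^{t\mathcal L}=O(e^{\sigma t})$.

Let $\lambda_*>0$ be the largest real part of an eigenvalue. By density, there is a real even $h_0\in C_c^\infty(\mathcal S)$ with nonzero spectral projection on the eigenvalues of real part $\lambda_*$. Put $u(t)=e^{t\mathcal L}h_0$. By the Jordan form, there is an integer $j\ge0$ such that

$$c\,\Gamma(t)\le\|u(t)\|_4\le C\,\Gamma(t),\qquad \Gamma(t)=(1+t)^je^{\lambda_*t},\qquad t\ge0.$$

In particular $\|\nabla U_{u(t)}\|_\infty\le C_1\Gamma(t)$ for some $C_1$. By (4.1),

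$$\|u(t)\|_4\le\|u(t-\tau)\|_4+C\int_{t-\tau}^t\|\nabla U_{u(s)}\|_\infty\,ds.$$

Fix $\tau$ so large that the first term on the right is at most $\frac12\|u(t)\|_4$ for all $t\ge\tau$. Then there is $c_1>0$ such that

$$\max_{t-\tau\le s\le t}\|\nabla U_{u(s)}\|_\infty\ge c_1\Gamma(t),\qquad t\ge\tau. \tag{7.1}$$

**Step 2: the bootstrap assumption.** Since $f_0>0$ on $\mathcal S$, we have $f_0+\delta h_0\ge0$ for small $\delta$. Let $f=f_0+h$ be the solution with this initial value. It is even, by uniqueness.

Put $\varepsilon(t)=\delta\Gamma(t)$, so that $\varepsilon(s)\le\varepsilon(t)e^{-\lambda_*(t-s)}$ for $s\le t$. We work on a time interval starting at $0$ on which

$$\|\nabla U_{h(t)}\|_\infty\le2C_1\varepsilon(t),\qquad\varepsilon(t)\le\varepsilon_0. \tag{7.2}$$

Here $\varepsilon_0$ is small, and the constants below do not depend on $\delta$ or $\varepsilon_0$.

Along the characteristics of $f$ we have $\dot E=-v\cdot\nabla U_h$. A characteristic that starts in $\overline{\mathcal S}$ at any time therefore stays in the compact set $\{E\le E_0/2\}$.

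Let $\Sigma=\nabla U_h\cdot\nabla_vf_0$, which is supported in $\overline{\mathcal S}$. Then

$$\partial_th+v\cdot\nabla_xh-\nabla U_f\cdot\nabla_vh=\Sigma.$$

Define $h_1$ by $\partial_th_1+Dh_1=\Sigma$ and $h_1(0)=\delta h_0$, and put $h_2=h-h_1$. Integration along the two flows gives

$$\|h(t)\|_\infty+\|h_1(t)\|_\infty\le C\varepsilon(t),$$

and the supports lie in a fixed compact set.

**Step 3: the field of $h_2$.** Consider the perturbed and the unperturbed characteristic that leave the same point of $\overline{\mathcal S}$ at time $s$. By Gronwall's lemma, their distance at time $t$ is at most

$$C\min\big\{1,\varepsilon(t)e^{\Lambda(t-s)}\big\}\le C\varepsilon(t)^\theta e^{\lambda_*(t-s)/2},$$

where we fix $\theta\in(0,1]$ with $\theta\Lambda\le\lambda_*/2$.

The functions $h$ and $h_1$ have the same initial value and the same source, and both flows preserve measure. For every Lipschitz function $\chi(x)$ it follows that

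$$\Big|\int\chi\,\rho_{h_2}(t)\,dx\Big|\le C\operatorname{Lip}(\chi)\,\varepsilon(t)^\theta\Big(\delta e^{\lambda_*t/2}+\int_0^t\varepsilon(s)e^{\lambda_*(t-s)/2}\,ds\Big)\le C\operatorname{Lip}(\chi)\,\varepsilon(t)^{1+\theta}.$$

Cut the kernel $x/|x|^3$ smoothly at radius $d$. The inner part has $L^1$ norm $O(d)$, and the outer part has Lipschitz constant $O(d^{-3})$. With $d=\varepsilon(t)^{\theta/4}$ we obtain

$$\|\nabla U_{h_2(t)}\|_\infty\le Cd\,\varepsilon(t)+Cd^{-3}\varepsilon(t)^{1+\theta}\le C\varepsilon(t)^{1+\theta/4}.$$

**Step 4: conclusion.** The function $h_1$ is the mild solution in $\mathcal X$ of

$$\partial_th_1=\mathcal Lh_1+\nabla U_{h_2}\cdot\nabla_vf_0.$$

Since $\|e^{t\mathcal L}\|\le Ce^{\lambda_*(1+\theta/8)t}$, Duhamel's formula gives $\|h_1(t)-\delta u(t)\|_4\le C\varepsilon(t)^{1+\theta/4}$. Together with Step 3,

$$\|\nabla U_{h(t)}-\delta\nabla U_{u(t)}\|_\infty\le C_2\,\varepsilon(t)^{1+\theta/4}. \tag{7.3}$$

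Fix $\varepsilon_0$ so small that $C_2\varepsilon_0^{\theta/4}\le\frac12\min\{C_1,c_1\}$. Then (7.3) strictly improves the first bound in (7.2). So (7.2) holds until the time at which $\varepsilon(t)=\varepsilon_0$, and this time is $O(|\log\delta|)$.

By (7.1) and (7.3), at some time $t_\delta$ no later than this we have $\|\nabla U_{h(t_\delta)}\|_\infty\ge c_1\varepsilon_0/2$. We also have

$$\|\nabla U_h\|_\infty\le C\|\rho_h\|_1^{1/3}\|\rho_h\|_\infty^{2/3},\qquad\|\rho_h\|_\infty\le C\varepsilon_0.$$

Hence $\|\rho_{h}(t_\delta)\|_1\ge c\,\varepsilon_0$.

It remains to account for translations. Suppose that $\|\rho_f(t_\delta)-\rho_{f_0}(\cdot-z_\delta)\|_1\to0$ along a sequence $\delta\to0$. Since $\rho_f$ and $\rho_{f_0}$ are even, the same holds with $-z_\delta$ in place of $z_\delta$. Thus

$$\|\rho_{f_0}(\cdot-z_\delta)-\rho_{f_0}(\cdot+z_\delta)\|_1\to0,$$

which forces $z_\delta\to0$. Then $\|\rho_h(t_\delta)\|_1\to0$, a contradiction. This proves (6.1). ∎
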